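\documentclass[10pt, reqno]{amsart}
\usepackage[a4paper, centering]{geometry}
\usepackage{amssymb}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\Z}{\mathbb{Z}} \nc{\ql}{\bar{\mathbb{Q}}_\ell} \nc{\fl}{\bar{\mathbb{F}}_\ell}
\nc{\bbX}{\mathbb{X}} \nc{\bbU}{\mathbb{U}} \nc{\bbV}{\mathbb{V}} \nc{\bbG}{\mathbb{G}}
\nc{\calA}{\mathcal{A}} \nc{\calE}{\mathcal{E}} \nc{\calO}{\mathcal{O}}
\nc{\calM}{\mathcal{M}} \nc{\calP}{\mathcal{P}}
\nc{\scrC}{\mathscr{C}} \nc{\scrD}{\mathscr{D}} \nc{\scrF}{\mathscr{F}} \nc{\scrJ}{\mathscr{J}}
\nc{\scrK}{\mathscr{K}} \nc{\scrM}{\mathscr{M}} \nc{\scrP}{\mathscr{P}} \nc{\scrS}{\mathscr{S}}
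\nc{\scrT}{\mathscr{T}}
\nc{\Rad}{\mathsf{R}} \nc{\bba}{\mathbf{a}} \nc{\La}{\Lambda} \nc{\la}{\lambda} \nc{\al}{\alpha}
\nc{\Fl}{\mathrm{Fl}} \nc{\IC}{\mathrm{IC}} \nc{\av}{\mathrm{av}} \nc{\pr}{\mathrm{pr}}
\nc{\mon}{\mathrm{mon}} \nc{\fin}{\mathrm{fin}} \nc{\IW}{\mathcal{IW}}
\nc{\Spr}{\hat{\mathcal{N}}_{H,\mathrm{Spr}}}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf} \DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Pro}{Pro} \DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp} \DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\colim}{colim}
\nc{\frakp}{\mathfrak{p}} \nc{\frakm}{\mathfrak{m}}

\begin{document}

\title[Arkhipov--Bezrukavnikov at arbitrary depth]{The Arkhipov--Bezrukavnikov equivalence in mixed characteristic at arbitrary depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
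We extend the Arkhipov--Bezrukavnikov equivalence for $p$-adic groups from Iwahori level to arbitrary depth. For every split reductive group and every character sheaf $\chi$ on the positive loop group of a split maximal torus, we identify the Whittaker category of the $\chi$-twisted flag variety with perfect complexes on the Springer stack of the connected centralizer of $\chi$ in the dual group. There is no condition on the type of the group, on $p$, or on the ramification of $\chi$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\breve{\mathbb{Q}}_p$ with absolute Galois group $\Gamma$, and let $G$ be a split connected reductive $F$-group with split maximal torus $T$. Ansch\"utz, Louren\c{c}o, Wu and Yu \cite[Theorem 1.5]{ALWY} proved a $p$-adic version of the equivalence of Arkhipov--Bezrukavnikov \cite{AB09}. If $G$ has no factor of type $E_8$, $F_4$ or $G_2$, it identifies Iwahori--Whittaker sheaves on the Witt vector affine flag variety with perfect complexes on the Springer stack of the dual group $\hat G$. Among the homomorphisms from $\Gamma$ to a Borel subgroup $\hat B\subset\hat G$, this accounts for those with trivial projection to $\hat T$. Our goal is to allow an arbitrary continuous homomorphism $\Gamma\to\hat T$, however wildly ramified, for every split $G$ and every $p$. The coefficient field in this introduction is $\ql$ unless we say otherwise. We first describe what is known for functions.

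\subsection{Hecke algebras}
Let $F_0$ be a $p$-adic field with finite residue field. The Iwahori-fixed vectors in the Gelfand--Graev representation of $G(F_0)$ form the anti-spherical module of the Iwahori--Hecke algebra, see \cite{CS18}. This is the statement that the AB equivalence categorifies. The other principal series blocks come from characters $\chi$ of $T(O_{F_0})$. Roche \cite{Roc98} extended $\chi$ to a compact open subgroup and identified the resulting Hecke algebra with the Iwahori--Hecke algebra of a possibly disconnected endoscopic group. Mishra--Pattanayak \cite{MP20} showed that the corresponding part of the Gelfand--Graev representation is again anti-spherical. Both papers exclude small primes, for instance $p=2$ in types $B$, $C$, $D$ and $p\le 7$ in types $E_7$, $E_8$. For a computation of the Hecke algebra parameters at all primes by other means, see \cite[\S4.1]{Sol21}.

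Small primes do behave differently. For large $p$, the centralizer in $\hat G$ of a finite $p$-subgroup of $\hat T$ is a Levi subgroup, and one expects to reach depth zero by passing to it. In contrast, wild inertia can have centralizer $\mathrm{Sp}_{2a}\times\mathrm{Sp}_{2b}\subset\mathrm{Sp}_{2a+2b}$ for $p=2$, centralizer $\mathrm{SL}_3\subset G_2$ for $p=3$, and a centralizer of type $A_4\times A_4$ in $E_8$ for $p=5$. Our theorem covers all of these cases.

\subsection{The AB equivalence at arbitrary depth}
Let $\chi$ be a character sheaf on $L^+T$. By Serre's class field theory \cite{Ser61}, it amounts to a continuous homomorphism $\Gamma\to\hat T$. For a root $\al$, let $\chi_\al$ be the pullback of $\chi$ along $\al^\vee$ and let $d_\al$ be its depth. The roots with trivial $\chi_\al$ are those of a split group $H$ with maximal torus $T$. Its dual $\hat H$ is the connected centralizer of the image of $\Gamma$ in $\hat G$. We write $\Spr$ for the Springer resolution of $\hat H$.

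To a generic point $x$ of the apartment we attach the group $J_x\subset LG$ generated by $L^+T$ and by the root subgroups of depth at least $d_\al/2$ at $x$. One choice of $x$ gives Roche's group. We show that $\chi$ extends to $J_x$ for every $p$. Let $\scrD_\chi$ be the Whittaker category of $\chi$-twisted constructible complexes on $LG/J_x$, see Definition~\ref{def:whit}. It is formed with the whole loop group $LU^-$ of a maximal unipotent subgroup of $G$, so its definition makes no reference to $H$. Up to equivalence it does not depend on $x$.

\begin{theorem}[Theorem~\ref{thm:AB}]\label{intro:AB}
For every split $G$, every $p$ and every $\chi$, there is an equivalence
\[
\scrF_\chi\colon \Perf([\hat H\backslash\Spr])\xrightarrow{\ \sim\ }\scrD_\chi .
\]
It sends line bundles to Wakimoto objects, exotic (co)standard objects to (co)standard objects, and $V\otimes\calO$ to a tilting object for every $V\in\Rep(\hat H)$.
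\end{theorem}

If $\chi$ is trivial, then $H=G$, the group $J_x$ is an Iwahori subgroup, and $\scrD_\chi$ is the Iwahori--Whittaker category of \cite{ALWY}, see Lemma~\ref{lem:baby}.

The proof has a geometric half and an algebraic half. For the first, we move $x$ through the apartment and compare the categories by Radon transforms. For a root outside $H$, crossing a wall and coming back gives the identity. The remaining walls produce (co)standard functors $\ast\Delta_w$ and $\ast\nabla_w$, indexed by the Iwahori--Weyl group $W$ of $H$.

\begin{theorem}[Proposition~\ref{prop:vacuum}, Theorem~\ref{thm:exc}]\label{intro:exc}
Let $W_\fin\subset W$ be the finite Weyl group of $H$ centered at the point $o=-\frac12\sum_{\al>0}d_\al\al^\vee$. There is an object $\Xi\in\scrD_\chi$ with $\Xi\ast\Delta_w\simeq\Xi$ for all $w\in W_\fin$. The objects $\Xi\ast\Delta_w$ and $\Xi\ast\nabla_w$, for $w\in W_\fin\backslash W$, form dual exceptional collections, each of which generates $\scrD_\chi$.
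\end{theorem}

At Iwahori level one proves this by listing the orbits that carry a Whittaker local system. We have no such list at positive depth, so we push $x$ far into a Weyl chamber instead. There, every object becomes a successive extension of skyscrapers at $T$-fixed points, by a geometric form of the Bruhat filtration of \cite{BZ77}. A Gauss sum relates the skyscrapers for two neighbouring Weyl chambers, and these Gauss sums determine the point $o$.

The second half shows that Theorem~\ref{intro:exc} and the rank one theory determine the category. It also works with modular coefficients.

\begin{theorem}[Theorem~\ref{thm:endo}]\label{intro:endo}
Take coefficients in $\ql$ or $\fl$, for any prime $\ell\ne p$. Then $\scrD_\chi$ is equivalent to the Iwahori--Whittaker category of $H$, formed in equal or in mixed characteristic. The equivalence matches standard, costandard and Wakimoto objects.
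\end{theorem}

Here we follow Soergel's method. We deform the tilting objects as in \cite{BY13}, and embed them into the regular quotient by the argument of \cite{BBM04}. Their images are modules with a decomposition of the generic fiber, in the style of Abe \cite{Abe21}. Related descriptions appear in \cite{MR18,BR22}. Theorem~\ref{intro:AB} then follows by applying \cite{AB09} to $H$.

\subsection{Relation to other work}
In depth zero, endoscopy for Hecke categories is due to Lusztig--Yun \cite{LY20} for reductive groups, and to Li \cite{Li20} and Dhillon--Li--Yun--Zhu \cite{DLYZ25} for loop groups. Bando \cite{Ban23} and Yun--Zhu \cite{YZ25} compare depth zero Hecke categories in equal and mixed characteristic. Over Laurent series fields, the AB equivalence has been extended to tamely ramified groups by \c{C}ilo\u{g}lu \cite{Cil24}, to large modular characteristics by Bezrukavnikov--Riche \cite{BR24}, and to universal tame monodromy with integral Betti coefficients by Dhillon--Taylor \cite{DT25}. In view of these works, what is new here is the case of positive depth.

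In positive depth, Kamgarpour--Schedler \cite{KS10} geometrized Roche's Hecke algebra for regular $\chi$, in which case $H=T$, and stated conjectures for general $\chi$. They work in equal characteristic and restrict $p$. See \cite[\S1.1]{DLYZ25} for the expected reduction to depth zero when $p$ is not small, and for the work of Xia and of Yang on it. We do not need to determine the Hecke category of $(J_x,\chi)$.

Two things are not proved here. First, we do not construct a central functor by nearby cycles at positive depth. Accordingly $\scrF_\chi$ depends on choices, and for trivial $\chi$ we make no new claim about the particular functor of \cite{ALWY}. Second, with coefficients in $\fl$, Theorem~\ref{intro:endo} gives a coherent description only when one is known for $H$ at Iwahori level, as in \cite[\S9.4]{BR24}.

\subsection{Notation}
We begin with fields and groups.
\begin{itemize}
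\item $k=\bar{\mathbb{F}}_p$, and $F$ is a finite extension of $\breve{\mathbb{Q}}_p$ or is $k(\!(t)\!)$. It has valuation $v$, valuation ring $O$, maximal ideal $\frakp$ and uniformizer $\varpi$.
\item All $k$-schemes are perfect, and $L$, $L^+$ are the loop functors \cite{Zhu17}. We regard $\frakp^m$, $\bbU^0=O^\times$ and $\bbU^m=1+\frakp^m$ ($m\geq1$) as group schemes over $k$.
\item $G$ is pinned, with Borel subgroup $B=TU$ and opposite unipotent radical $U^-$. Its roots are $\Phi\supset\Phi^+$, with root homomorphisms $u_\al$, and $2\rho^\vee$ is the sum of the positive coroots.
\item $\bbX$ is the cocharacter lattice of $T$, and $\calA=\bbX\otimes\mathbb{R}$ is the apartment. The group $N_G(T)(F)$ acts on $\calA$, with $\varpi^\nu$ translating by $-\nu$. Thus conjugation by $n$ takes the group $u_\al(\frakp^m)$ of the affine root $\al+m$ to the group of $(\al+m)\circ n^{-1}$.
\end{itemize}
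We use two identities coming from $\mathrm{SL}_2$, in which $\dot s_\al$ is the usual lift of the reflection:
\begin{align}
u_{-\al}(a)\,u_\al(b)&=u_\al(b/c)\,\al^\vee(c)^{-1}\,u_{-\al}(a/c),\qquad c=1+ab,\label{eq:sl2a}\\
u_\al(b)&=u_{-\al}(b^{-1})\,\dot s_\al\,\al^\vee(b)^{-1}\,u_{-\al}(b^{-1}).\label{eq:sl2b}
\end{align}
To \emph{rescale by $h\in\Z$} means to replace $u_{\pm\al}(a)$ by $u_{\pm\al}(\varpi^{\mp h}a)$. Both identities persist, with $\dot s_\al$ now lifting the reflection in the hyperplane $\al=h$.

Next come the sheaves.
\begin{itemize}
\item The coefficient field $\La$ is $\ql$ or $\fl$, with $\ell\neq p$. We fix a generator of $\Z_\ell(1)$.
\item Derived categories are stable $\infty$-categories, $\Hom^\bullet$ is the graded Hom, and $\langle-\rangle$ is the closure under cones and shifts. We write $A\approx B$ if $A$ is isomorphic to a shift of $B$.
\item A character sheaf on a connected pro-algebraic group is a multiplicative local system of rank one, pulled back from a finite-dimensional quotient. A non-trivial character sheaf on a connected algebraic group has vanishing $R\Gamma_c$.
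\item $\chi$ is a character sheaf on $L^+T$ and $\chi_\al=(\al^\vee)^*\chi$. The depth $d_\al=d_{-\al}$ is the least $d\ge0$ such that $\chi_\al$ is trivial on $\bbU^{d+1}$.
\item $\Phi_H$ is the set of roots with trivial $\chi_\al$, $\Phi_H^+=\Phi_H\cap\Phi^+$, and $W_H$ is the Weyl group of $\Phi_H$.
\item $R$ is the completion of $\La[\bbX]$ at the augmentation ideal, $\frakm$ its maximal ideal, and $Q$ its fraction field. Finite length $R$-modules are the same as unipotent local systems on $T_k$.
\end{itemize}

\section{Geometry of the level subgroups}

In this section, we construct the groups $J_x$ and extend $\chi$ to them. Lemma~\ref{lem:comm} is the only place in the paper where small primes need separate attention.

\subsection{Walls and chambers}
A \emph{wall} is a hyperplane $\al=d_\al/2+m$ in $\calA$, with $\al\in\Phi$ and $m\in\Z$. It is an \emph{$H$-wall} if $\al\in\Phi_H$. A \emph{chamber} is a connected component of the complement of all walls, and we denote it by any of its points. For $x\in\calA$ put
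\[
f_x(\al)=\lceil d_\al/2-\al(x)\rceil,\qquad U_{\al,x}=u_\al(\frakp^{f_x(\al)}).
\]
These are constant on chambers, and for a chamber $x$ we have
\begin{equation}\label{eq:sum}
f_x(\al)+f_x(-\al)=d_\al+1 .
\end{equation}

\begin{lemma}\label{lem:comm}
Let $x\in\calA$ and let $\al,\beta$ be non-proportional roots. The commutators of $U_{\al,x}$ with $U_{\beta,x}$ lie in the product of the $U_{\gamma,x}$, for the roots $\gamma=i\al+j\beta$ with $i,j\ge1$.
\end{lemma}

\begin{proof}
In Chevalley's formula, the $\gamma$-component of $[u_\al(a),u_\beta(b)]$ is $u_\gamma(Ca^ib^j)$ for an integer $C$, which we view in $F$. Put $d=\max(d_\al,d_\beta)$. It suffices to prove that
\begin{equation}\label{eq:depth}
d_\gamma\le 2v(C)+d,
\end{equation}
because then $v(Ca^ib^j)\ge v(C)+d/2-\gamma(x)\ge d_\gamma/2-\gamma(x)$ for the $a,b$ in question. We have
\[
\gamma^\vee=i\,\frac{|\al|^2}{|\gamma|^2}\,\al^\vee+j\,\frac{|\beta|^2}{|\gamma|^2}\,\beta^\vee .
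\]
If both coefficients are integers, then $d_\gamma\le d$. Otherwise $\al$ and $\beta$ are short and $\gamma$ is long. This happens in $B_2$ when $\al\perp\beta$ and $\gamma=\al+\beta$. It happens in $G_2$ when the angle between $\al$ and $\beta$ is $\pi/3$ and $\gamma=\al+\beta$, and when the angle is $2\pi/3$ and $\gamma\in\{2\al+\beta,\al+2\beta\}$. In each case $C=\pm r$, where $r=|\gamma|^2/|\al|^2\in\{2,3\}$. Moreover $r\gamma^\vee=i\al^\vee+j\beta^\vee$, so the pullback of $\chi_\gamma$ along the $r$-th power map is trivial on $\bbU^{d+1}$.

If $r\ne p$, this map is an automorphism of $\bbU^{d+1}$, and $d_\gamma\le d$. If $r=p$ and $F$ has characteristic $p$, then $C=0$ and there is nothing to prove. In the remaining case put $e=v(p)=v(C)$ and $m=\max(d,e)+1$. As $m>e/(p-1)$, the $p$-th power map is an isomorphism $\bbU^m\to\bbU^{m+e}$. Hence $d_\gamma\le m+e-1\le d+2e$, which is \eqref{eq:depth}.
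\end{proof}

Let $\Psi$ be an additively closed subset of a positive system. By Lemma~\ref{lem:comm} and \cite[6.1.6]{BT72}, the product $U_{\Psi,x}=\prod_{\al\in\Psi}U_{\al,x}$ is a group and is independent of the order of the factors. When a positive system $\Psi$ and a simple root $\al$ of $\Psi$ are understood, we abbreviate $V^\pm_x=U_{\pm(\Psi\setminus\{\al\}),x}$. These two groups are normalized by $L^+T$ and by $U_{\pm\al,x}$.

\begin{proposition}\label{prop:J}
Let $x$ be a chamber and $\Psi$ a positive system. Then $J_x=U_{-\Psi,x}\cdot L^+T\cdot U_{\Psi,x}$ is a closed subgroup of finite codimension in an Iwahori subgroup. The pullback of $\chi$ along the projection $J_x\to L^+T$ is a character sheaf, again denoted $\chi$. The pair $(J_x,\chi)$ is independent of $\Psi$.
\end{proposition}

\begin{proof}
The affine roots $\al+f_x(\al)$ are positive at $x$. So the $U_{\al,x}$ lie in the Iwahori subgroup of any alcove of $G$ whose closure contains the point $x$. By the Iwahori decomposition, $U_{-\Psi,x}\times L^+T\times U_{\Psi,x}$ is a closed subscheme of that group and contains a congruence subgroup.

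Let $\al$ be simple in $\Psi$. The subschemes attached to $\Psi$ and to $s_\al\Psi$ are
\[
V_x^-\,(U_{-\al,x}\,L^+T\,U_{\al,x})\,V_x^+\quad\text{and}\quad V_x^-\,(U_{\al,x}\,L^+T\,U_{-\al,x})\,V_x^+ .
\]
Apply \eqref{eq:sl2a}, in which $c\in\bbU^{d_\al+1}$ by \eqref{eq:sum}. It shows that the brackets agree and that their projections to $L^+T$ differ by $\al^\vee(c)$. As $\chi_\al$ is trivial on $\bbU^{d_\al+1}$, the two pullbacks of $\chi$ are isomorphic. This proves independence of $\Psi$.

Let $K$ be $L^+T$ or one of the $U_{\al,x}$, and in the second case choose $\Psi$ with $\al\in-\Psi$. Then $J_x$ is visibly stable under left multiplication by $K$, and the pullback of $\chi$ along $K\times J_x\to J_x$ is $\chi|_K\boxtimes\chi$. Since $J_x$ is a product of such subgroups $K$, it is a group and $\chi$ is multiplicative.
\end{proof}

For chambers $x,y$ and a set of roots $\Psi$, write $x\le_\Psi y$ if $U_{\al,x}\subset U_{\al,y}$ for all $\al\in\Psi$. This holds for any positive system for which $y-x$ is dominant. If $x\le_\Psi y$ for a positive system $\Psi$, then $J_x\cap J_y=U_{-\Psi,y}\,L^+T\,U_{\Psi,x}$, the two extensions of $\chi$ agree on this group, and
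\begin{equation}\label{eq:quot}
J_y/(J_x\cap J_y)=U_{\Psi,y}/U_{\Psi,x},\qquad J_x/(J_x\cap J_y)=U_{-\Psi,x}/U_{-\Psi,y}.
\end{equation}
Both are affine spaces. Their dimension is the number $\dist(x,y)$ of walls between $x$ and $y$.

\subsection{The endoscopic Weyl group}
For $\gamma\in\Phi_H$, the formula $s_\gamma(t)=t\cdot\gamma^\vee(\gamma(t))^{-1}$ shows that $s_\gamma$ fixes $\chi$. Hence the subgroup $W=\bbX\rtimes W_H$ of $N_G(T)(F)/T(O)$ permutes the walls and the $H$-walls. By Proposition~\ref{prop:J}, conjugation by a lift $\dot w$ of $w\in W$ takes $(J_x,\chi)$ to $(J_{wx},\chi)$. We write $t_\nu\in W$ for the class of $\varpi^\nu$. For a positive system $\Psi$ put
\[
\sigma_\Psi=\frac12\sum_{\al\in\Psi}d_\al\al^\vee,\qquad\text{and let}\quad o=-\sigma_{\Phi^+}.
\]
Then $o+\sigma_\Psi\in\bbX$. If $\gamma\in\Phi_H$ is simple in $\Psi$, then $d_\gamma=0$, and $s_\gamma$ permutes $\Psi\setminus\{\gamma\}$ preserving depths. Therefore
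\begin{equation}\label{eq:sigma}
\gamma(\sigma_\Psi)=0 .
\end{equation}
Every root is simple in some $\Psi$, so $\gamma(o)\in\Z$ for all $\gamma\in\Phi_H$. Let
\[
\bba=\{x\in\calA : 0<\gamma(x-o)<1\text{ for all }\gamma\in\Phi_H^+\}.
\]
This is an alcove for the $H$-walls. It determines the simple reflections and the length function $\ell$ of $W$, as well as the subgroup $\Omega$ of elements of length zero. Let $W_\fin$ be generated by the reflections in the $H$-walls through $o$. Moving the origin to $o$ identifies $W=\bbX\rtimes W_\fin$, with all this structure, with the Iwahori--Weyl group of $H$.

\begin{lemma}\label{lem:P}
Let $x$ be a chamber with a face in an $H$-wall, with root $\al$ and reflection $s$. There is a closed subgroup $P_x\subset LG$ containing $J_x$ and $J_{sx}$, to which $\chi$ extends as a character sheaf. Its reductive quotient $\bar P$ has semisimple rank one, and $J_x$, $J_{sx}$ are the preimages of opposite Borel subgroups of $\bar P$.
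\end{lemma}

\begin{proof}
Let $z$ be a point of the face which lies on no other wall, and choose $\Psi$ in which $\al$ is simple. The groups $V^\pm$ are the same for $x$, $sx$ and $z$. Let $\calM$ be generated by $L^+T$ and $U_{\pm\al,z}$. Since $d_\al=0$, it is the positive loop group of a reductive $O$-model of the Levi subgroup with roots $\pm\al$. It normalizes $V^\pm$, so
\[
P_x:=V^-V^+\calM=J_x\calM=\calM J_x
\]
is a group. The groups $V^\pm$ lie in the pro-unipotent radical of the parahoric subgroup of $z$. The Iwahori decomposition of that radical shows that $P_x\simeq V^-\times V^+\times\calM$ is closed and has the same reductive quotient as $\calM$. This gives the last assertion.

The homomorphism $L^+\mathrm{SL}_2\rtimes L^+T\to\calM$ is surjective. Its kernel is a copy of $\bbU^0$, which maps to $L^+T$ by $\al^\vee$. The pullback of $\chi$ to the semidirect product is trivial on this connected kernel, so it descends to a character sheaf $\chi_\calM$ on $\calM$. Let $\calE$ be the pullback of $\chi_\calM$ to $P_x$. It is $(\calM,\chi_\calM)$-equivariant on both sides, and it restricts to $\chi$ on $J_x$ and on $J_{sx}$. Hence its pullback along $J_x\times\calM\to P_x$ is $\chi\boxtimes\chi_\calM$. This map has a section, so $\calE$ is also left $(J_x,\chi)$-equivariant, and therefore multiplicative.
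\end{proof}

\section{Radon transforms}

In this section, we compare the sheaves attached to different chambers and obtain the (co)standard functors.

\subsection{Twisted and monodromic sheaves}
Let $x$ be a chamber and let $J_x^+$ be the pro-unipotent radical of $J_x$. The quotient $\Fl_x=LG/J_x$ is a bundle of affine spaces over an affine flag variety, so it is ind-perfectly of finite type \cite{Zhu17,BS17}. The projection $\pi\colon LG/J_x^+\to\Fl_x$ is a $T_k$-torsor.

Let $\scrC_x$ be the category of constructible complexes $A$ on $LG$ with bounded support which are $(J_x,\chi)$-equivariant on the right, so that $A_{gj}\simeq A_g\otimes\chi_j$. As usual, it is defined on the quotient of $LG$ by a deep congruence subgroup. We view its objects as complexes on $\Fl_x$ twisted by a gerbe, which is trivialized by any local section of $LG\to\Fl_x$. The same applies to $J_x^+$. Let $\scrC_x^\mon=\langle\pi^*\scrC_x\rangle$ be the category of \emph{monodromic} twisted complexes on $LG/J_x^+$.

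The ring $R$ acts on the identity functor of $\scrC_x^\mon$ by monodromy along the fibers of $\pi$, and $\frakm$ acts by zero on $\pi^*\scrC_x$. The functor $\pi^*$ has the left adjoint $\pi_\sharp=\pi_![2\dim T]$. By the projection formula, the fiber of the counit $\pi_\sharp\pi^*A\to A$ is a successive extension of the objects
\begin{equation}\label{eq:counit}
A\otimes H_j(T_k,\La)[j],\qquad j\ge1 .
\end{equation}

\begin{definition}
Let $q_x,q_y$ be the projections from $LG/(J_x\cap J_y)$ to $\Fl_x$ and $\Fl_y$. The \emph{Radon transform} is $\Rad_{x,y}=q_{y!}\,q_x^*[\dist(x,y)]\colon\scrC_x\to\scrC_y$.
\end{definition}

The same formula for $J_x^+$ and $J_y^+$ commutes with $\pi^*$ and $\pi_\sharp$ by base change. It defines an $R$-linear functor $\Rad_{x,y}\colon\scrC_x^\mon\to\scrC_y^\mon$. Unless stated otherwise, what follows holds for both versions. If $x\le_\Psi y$ for a positive system $\Psi$, then \eqref{eq:quot} gives
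\begin{equation}\label{eq:stalk}
(\Rad_{x,y}A)_g\approx R\Gamma_c(U_{\Psi,y}/U_{\Psi,x},\ u\mapsto A_{gu}).
\end{equation}
For $w\in W$, we write $A\dot w$ for the right translate of $A$ by $\dot w$. It belongs to the chamber $w^{-1}x$. Translation commutes with Radon transforms. Up to isomorphism it is independent of the lift $\dot w$, since translation by an element of $T(O)$ is isomorphic to the identity on equivariant and on monodromic complexes.

\subsection{Crossing a wall}

\begin{lemma}\label{lem:fourier}
If $x$ and $y$ are separated by a single wall, which is not an $H$-wall, then $\Rad_{y,x}\Rad_{x,y}\simeq\mathrm{id}$.
\end{lemma}

\begin{proof}
Let $\al$ be the root of the wall with $\al(y)>\al(x)$, and let $d=d_\al$. After rescaling,
\[
U_{\al,x}=u_\al(\frakp),\quad U_{\al,y}=u_\al(O),\quad U_{-\al,x}=u_{-\al}(\frakp^d),\quad U_{-\al,y}=u_{-\al}(\frakp^{d+1}).
\]
The composite is pull-push along the fiber square of $q_y$. Restriction to the diagonal gives a natural map $\Rad_{y,x}\Rad_{x,y}A\to q_{x!}q_x^*A[2]\simeq A$. This construction is compatible with $\pi^*$, so it suffices to show that the map is invertible for $A\in\scrC_x$. By \eqref{eq:stalk}, the stalk of its fiber at $g$ is, up to shift, the compactly supported cohomology of
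\[
(a,b)\longmapsto A_{g\,u_{-\al}(a)u_\al(b)}\qquad\text{on}\quad \frakp^d/\frakp^{d+1}\times(O/\frakp)^\times .
\]

Suppose that $d>0$, and fix a unit $b$. By \eqref{eq:sl2a}, the complex on the $a$-line is $A_{gu_\al(b)}\otimes\chi_\al^{-1}(1+ab)$. The map $a\mapsto 1+ab$ identifies this line with $\bbU^d/\bbU^{d+1}$, on which $\chi_\al$ is non-trivial. So the cohomology vanishes.

Suppose that $d=0$. By \eqref{eq:sl2b}, the complex is $A_{gu_{-\al}(a+b^{-1})\dot s_\al}\otimes\chi_\al^{-1}(b)$. Here $\chi_\al$ is a non-trivial character sheaf on $(O/\frakp)^\times$. So the cohomology vanishes on each curve $a+b^{-1}=\text{constant}$.
\end{proof}

At an $H$-wall we find the usual rank one theory.

\begin{lemma}\label{lem:rankone}
Let $x$ be a chamber with a face in an $H$-wall, with root $\al$ and reflection $s$. The functor $A\mapsto A\ast\Delta_s:=\Rad_{sx,x}(A\dot s)$ is an autoequivalence. Denote its inverse by $\ast\nabla_s$.
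\begin{enumerate}
\item For $A\in\scrC_x$ put $A\ast\IC_s=\pr_x^*\pr_{x!}A[1]$, where $\pr_x\colon\Fl_x\to LG/P_x$. There are natural triangles
\[
A\to A\ast\Delta_s\to A\ast\IC_s,\qquad A\ast\IC_s\to A\ast\nabla_s\to A .
\]
In particular, the cone of the composite $A\ast\Delta_s\to A\ast\nabla_s$ lies in $\langle A\rangle$.
\item Put $a_s=e^{\al^\vee}-1\in R$. For $X\in\scrC_x^\mon$, let $X/a_s$ be the cone of $a_s$ on $X$. There is a natural triangle $X\ast\Delta_s\to X\ast\nabla_s\to X/a_s$.
\item Put $\Theta_sX=X\times_{X/a_s}(X\ast\nabla_s)$. There are natural triangles
\begin{equation}\label{eq:theta}
X\ast\Delta_s\to\Theta_sX\to X,\qquad X\to\Theta_sX\to X\ast\nabla_s ,
\end{equation}
and $\Theta_s\pi^*(A\ast\IC_s)=0$ for all $A\in\scrC_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar B=T_k\bar U$ be the image of $J_x$ in $\bar P$. By Lemma~\ref{lem:P}, the twisting gerbe is pulled back from $LG/P_x$. Hence ordinary complexes on $\bar B\backslash\bar P/\bar B$ and on $\bar U\backslash\bar P/\bar U$ act by right convolution, and it suffices to check the assertions on kernels.

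On $\scrC_x$ our functor is convolution with the standard sheaf on $\bar P/\bar B=\mathbb{P}^1$. It is inverse to the costandard sheaf, and (1) expresses their composition series; see \cite[\S3.1]{ALWY}. On $\scrC_x^\mon$ our functor is convolution with the free-monodromic standard pro-sheaf $\hat\Delta_s$. Its inverse is the costandard one $\hat\nabla_s$, and the unit is the free pro-unipotent local system $\hat\delta$ on $T_k$; see \cite[\S4, Appendix C]{BY13}, and \cite{BR22} for modular coefficients. By \eqref{eq:sl2b}, the local monodromy of $\hat\Delta_s$ around the closed cell is $e^{\pm\al^\vee}$. So the restriction of $\hat\nabla_s$ to the closed cell is $\hat\delta/a_s$, which gives (2).

The triangles \eqref{eq:theta} follow from (2). Finally, $\IC_s\ast\Delta_s\simeq\IC_s[-1]$ and $\IC_s\ast\nabla_s\simeq\IC_s[1]$. Normalize perverse degrees so that $\pi^*\IC_s$ has degree $0$. By \eqref{eq:theta}, the kernel $\Theta_s\pi^*\IC_s$ lies both in degrees $[0,1]$ and in degrees $[-1,0]$, and its class in the Grothendieck group is zero. Thus it vanishes.
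\end{proof}

\begin{proposition}\label{prop:radon}
Every $\Rad_{x,y}$ is an equivalence. If no $H$-wall separates $y$ from both $x$ and $z$, then $\Rad_{y,z}\Rad_{x,y}\simeq\Rad_{x,z}$.
\end{proposition}

\begin{proof}
Suppose first that no wall at all separates $y$ from both $x$ and $z$. Then distances add, and $x\le_\Psi y\le_\Psi z$ for any positive system $\Psi$ with $x\le_\Psi z$. Hence $J_x\cap J_z\subset J_y=(J_y\cap J_z)(J_x\cap J_y)$. So the fiber product of the two correspondences over $\Fl_y$ is $LG/(J_x\cap J_z)$, and the formula follows by base change. Applying this along a minimal gallery, we deduce the first assertion from Lemmas~\ref{lem:fourier} and~\ref{lem:rankone}.

In general, we use induction on $\dist(y,z)$. Let $y'$ follow $y$ in a minimal gallery from $y$ to $z$. The triple $(x,y',z)$ again satisfies the hypothesis, so we need only show that $\Rad_{y,y'}\Rad_{x,y}\simeq\Rad_{x,y'}$. If the wall between $y$ and $y'$ does not separate $y$ from $x$, this is the case just treated. Otherwise it is not an $H$-wall, and $\Rad_{x,y}\simeq\Rad_{y',y}\Rad_{x,y'}$. We conclude by Lemma~\ref{lem:fourier}.
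\end{proof}

\subsection{(Co)standard functors}
We use Proposition~\ref{prop:radon} to identify the categories attached to all chambers $x\subset\bba$. For $w\in W$ define
\[
A\ast\Delta_w=\Rad_{w^{-1}x,x}(A\dot w),
\]
and let $\ast\nabla_w$ be the inverse of $\ast\Delta_{w^{-1}}$. By the same proposition, these functors are independent of $x\subset\bba$. They satisfy $\ast\Delta_\omega\simeq\ast\nabla_\omega$ for $\omega\in\Omega$, and
\begin{equation}\label{eq:braid}
A\ast\Delta_w\ast\Delta_{w'}\simeq A\ast\Delta_{ww'},\qquad A\ast\nabla_w\ast\nabla_{w'}\simeq A\ast\nabla_{ww'}\qquad\text{if }\ell(ww')=\ell(w)+\ell(w').
\end{equation}
For a simple reflection $s$, we may choose $x\subset\bba$ with a face in the wall of $s$, so Lemma~\ref{lem:rankone} applies. If $X$ is monodromic, the action of $r\in R$ on $X\ast\Delta_w$ and on $X\ast\nabla_w$ is induced by the action of $w(r)$ on $X$.

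Write $\nu\in\bbX$ as $\nu_1-\nu_2$, with $\nu_1,\nu_2$ dominant for $\Phi_H^+$. As in \cite{AB09}, the \emph{Wakimoto functor} $A\ast\scrJ_\nu=A\ast\nabla_{t_{\nu_1}}\ast\Delta_{t_{-\nu_2}}$ depends only on $\nu$, by \eqref{eq:braid}.

\section{Whittaker averaging}

In this section, we define the Whittaker category and prove Theorem~\ref{intro:exc}.

\subsection{The Whittaker category}
Choose a character sheaf on $L\bbG_a=\bigcup_m\frakp^{-m}$ which is trivial on $\frakp$ and induces an Artin--Schreier sheaf on $O/\frakp$. One is obtained by writing $F=\breve F_0$ for a local field $F_0$ and pushing out the Lang torsor along an additive character of $F_0$. Let $\psi$ be its pullback to $N=LU^-$ along the sum of the coordinates of the negative simple roots. The group $N$ is the increasing union of the pro-unipotent groups
\[
N_i=\varpi^{2i\rho^\vee}\,L^+U^-\,\varpi^{-2i\rho^\vee},\qquad i\ge0 .
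\]
The left $(N_i,\psi)$-equivariant objects form a full subcategory of $\scrC_x$, and likewise of $\scrC^\mon_x$. The inclusion has a left adjoint $\av_i$, given up to shift by $!$-averaging against $\psi$. We have $\av_j\av_i\simeq\av_j$ for $j\ge i$.

\begin{definition}\label{def:whit}
The \emph{Whittaker category} $\scrD_x$ is the Verdier quotient of $\scrC_x$ by the objects killed by some $\av_i$. The same quotient of $\scrC_x^\mon$ is denoted $\scrM_x$. For $x\subset\bba$ we write $\scrD_\chi$ and $\scrM_\chi$.
\end{definition}

Thus
\begin{equation}\label{eq:hom}
\Hom^\bullet_{\scrD_x}(A,B)=\colim_i\,\Hom^\bullet_{\scrC_x}(A,\av_iB).
\end{equation}
The category $\Ind(\scrD_x)$ is the right orthogonal in $\Ind(\scrC_x)$ of the kernels of all $\av_i$. So it is the category of $(N,\psi)$-equivariant sheaves in the usual sense, compare \cite{Gai18}. By base change, $\av_i$ commutes with $\pi^*$, $\pi_\sharp$, right translations, Radon transforms and right convolutions. It then commutes with the inverse Radon transforms too. Everything in the previous section therefore descends to $\scrD_x$ and $\scrM_x$.

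The following notation lets us compute in $\scrD_x$ as with functions. Let $Y$ be a variety, $\calE$ a constructible complex on $Y$, and $g\colon Y\to LG$ a morphism. Then $g$ trivializes the pullback of the gerbe along $Y\to\Fl_x$, and we denote by $\int_Y\calE\,[g]\in\scrC_x$ the $!$-pushforward of $\calE$. For morphisms $u\colon Y\to N$ and $j\colon Y\to J_x$, we have
\begin{equation}\label{eq:rule}
\int_Y\calE\,[ugj]\simeq\int_Y\calE\otimes u^*\psi^{-1}\otimes j^*\chi^{-1}\,[g]\qquad\text{in }\scrD_x .
\end{equation}
For $j$, this is the definition of the twist. For $u$, choose $i$ with $u(Y)\subset N_i$, apply $\av_i$, and translate the averaging variable by $u$. When $Y$ is a quotient of connected pro-unipotent groups, we tacitly choose a section.

\subsection{Skyscrapers}
For $n\in N_G(T)(F)$ and a chamber $z$, let $\delta(n,z)\in\scrD_z$ be the skyscraper at the point $n$ of $\Fl_z$. Let $\Psi_n$ be the positive system for which $n^{-1}U^-n$ has roots $-\Psi_n$, and put $o_n=n^{-1}(0)\in\calA$. The stabilizer of our point in $N$ is $nU_{-\Psi_n,z}n^{-1}$, and $\chi$ is trivial on $U_{-\Psi_n,z}$.

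If $\al$ is simple in $\Psi_n$, the pullback of $\psi$ along $a\mapsto nu_{-\al}(a)n^{-1}$ is trivial on $\frakp^m$ exactly when $m>\al(o_n)$. Hence $\psi$ is trivial on the stabilizer exactly when $z$ lies in
\[
C_n=\{z\in\calA:\al(z-o_n)>-d_\al/2\text{ for all simple roots }\al\text{ of }\Psi_n\}.
\]
This is a translate of the Weyl chamber of $\Psi_n$. If $z\notin C_n$, then $\psi$ is already non-trivial on the stabilizer in $N_0$. In that case every $(N_i,\psi)$-equivariant object has zero stalk at $n$.

\begin{lemma}\label{lem:sky}
Let $n\in N_G(T)(F)$ and let $z,z'$ be chambers.
\begin{enumerate}
\item If $z\notin C_n$, then $\delta(n,z)=0$. If $z\in C_n$, then $\End^\bullet(\delta(n,z))=\La$.
\item If $\nu\ne0$ is dominant for $\Psi_n$, then $\Hom^\bullet(\delta(n\varpi^{-\nu},z),\delta(n,z))=0$.
\item If $z\in C_n$ and $z\le_{\Psi_n}z'$, then $\Rad_{z,z'}\delta(n,z)\approx\delta(n,z')$.
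\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $z\notin C_n$, then $\av_i\delta(n,z)=0$. Otherwise it is the extension by zero of a rank one local system on the $N_i$-orbit of $n$, shifted by twice the dimension of the orbit. Its costalk at $n$ is $\La$, spanned by the unit of the adjunction. Now use \eqref{eq:hom}.

(2) By \eqref{eq:hom}, it suffices to find a closed $N$-stable subset of $\Fl_z$ which contains $n$ but not $n\varpi^{-\nu}$. Write $n\varpi^{-\nu}=\varpi^{-\nu'}n$, so that $\nu'\ne0$ is dominant for $\Phi^+$. Choose a dominant character $\xi$ of $T$ with $\langle\xi,\nu'\rangle>0$. There is a non-zero $\varphi\in F[G]$ with $\varphi(utg)=\xi(t)\varphi(g)$ for $u\in U^-$ and $t\in T$. Since $J_z(k)$ is bounded and Zariski dense in $G$, the number $c=\min_{j\in J_z(k)}v(\varphi(nj))$ is finite. The locus of all $g$ such that $v(\varphi(gj))\ge c$ for every $j\in J_z(k)$ has the required properties.

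(3) By \eqref{eq:quot}, the left side is a shift of $\int\La\,[nu]$, with $u$ running over the affine space $U_{-\Psi_n,z}/U_{-\Psi_n,z'}$. Write $nu=(nun^{-1})n$ and apply \eqref{eq:rule}.
\end{proof}

The next lemma passes from one Weyl chamber to the next. It is the geometric form of the fact that the local coefficient of a rank one intertwining operator is a Gauss sum.

\begin{lemma}\label{lem:gauss}
Let $z\in C_n$, and let $\al\notin\Phi_H$ be a simple root of $\Psi_n$. There are $n'\in N_G(T)(F)$ and $z'\in C_{n'}$ such that
\[
\Psi_{n'}=s_\al\Psi_n,\qquad o_{n'}=o_n-d_\al\al^\vee,\qquad z\le_{\Psi_{n'}}z',\qquad \Rad_{z,z'}\delta(n,z)\approx\delta(n',z').
\]
\end{lemma}

\begin{proof}
Put $d=d_\al$ and rescale by $\al(o_n)$. Then $\dot s_\al$ fixes $o_n$, and the pullback $\psi'$ of $\psi$ along $a\mapsto nu_{-\al}(a)n^{-1}$ is trivial on $\frakp$ but not on $O$. Write $U_{\al,z}=u_\al(\frakp^m)$. The condition $z\in C_n$ and \eqref{eq:sum} give $m\le d$. Fix an integer $r>d$. Choose a chamber $z'$ with $U_{\al,z'}=u_\al(\frakp^{2r})$, on which all other simple roots of $\Psi_n$ are very large. Then $z\le_{s_\al\Psi_n}z'$ and $U_{-\al,z'}=u_{-\al}(\frakp^{d+1-2r})$.

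By \eqref{eq:quot}, $\Rad_{z,z'}\delta(n,z)$ is a shift of $\int\La\,[nu_\al(b)u]$, with $b\in\frakp^m/\frakp^{2r}$ and $u\in V_z^-/V_{z'}^-$. The group $U_{\al,z}$ normalizes $V_z^-$, and $\psi$ is trivial on $nV_z^-n^{-1}$. So \eqref{eq:rule} removes $u$, and
\[
\Rad_{z,z'}\delta(n,z)\approx\int_{b\in\frakp^m/\frakp^{2r}}\La\,[nu_\al(b)].
\]
We stratify by the valuation of $b$.

Let $E$ be the contribution of $\frakp^r/\frakp^{2r}$. For $b\in\frakp^r$ and $a\in O$, identity \eqref{eq:sl2a} gives $u_{-\al}(a)u_\al(b)=u_\al(b)j(a,b)$, where $j$ takes values in $J_{z'}$ and $j^*\chi$ is trivial. Indeed, $c=1+ab$ lies in $\bbU^r\subset\bbU^{d+1}$, and $b/c\equiv b$ modulo $\frakp^{2r}$. Integrating both sides also over $a\in O/\frakp$, we get from \eqref{eq:rule} that
\[
E\otimes R\Gamma_c(O/\frakp,\psi'^{-1})\simeq E\otimes R\Gamma_c(O/\frakp,\La).
\]
The left side is zero, so $E=0$.

Now let $v(b)=i$ with $m\le i<r$, and write $b^{-1}=\varpi^{-i}c$ with $c$ a unit. Then $u_{-\al}(b^{-1})\in J_{z'}$. By \eqref{eq:sl2b} and \eqref{eq:rule}, this stratum contributes $\Gamma_i\otimes\delta(n\dot s_\al\al^\vee(\varpi^{-i}),z')$, where
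\[
\Gamma_i=R\Gamma_c\bigl(\bbU^0/\bbU^{2r-i},\ \psi'(\varpi^{-i}c)^{-1}\otimes\chi_\al(c)^{-1}\bigr).
\]
If $i<d$, the first factor is constant on the cosets of $\bbU^d$, while $\chi_\al$ is non-trivial on $\bbU^d$. If $i>d$, the second factor is constant on the cosets of $\bbU^i$. On such a coset, $\varpi^{-i}c$ runs through an additive coset of $O$, and $\psi'$ is non-trivial on $O$. In both cases $\Gamma_i=0$.

Thus $\Rad_{z,z'}\delta(n,z)\approx\Gamma_d\otimes\delta(n',z')$ with $n'=n\dot s_\al\al^\vee(\varpi^{-d})$. This $n'$ has the stated $\Psi_{n'}$ and $o_{n'}$. The left side has $\End^\bullet=\La$, because $\Rad_{z,z'}$ is an equivalence. By Lemma~\ref{lem:sky}(1), this forces $z'\in C_{n'}$ and $\Gamma_d\approx\La$.
\end{proof}

\subsection{The vacuum object}
Write $x\preceq y$ for $x\le_{\Phi_H^+}y$. This preorder is directed, and $\Rad_{y,z}\Rad_{x,y}\simeq\Rad_{x,z}$ for $x\preceq y\preceq z$ by Proposition~\ref{prop:radon}. For $A\in\scrD_x$ and $B\in\scrD_y$, write $A\sim B$ if $\Rad_{x,z}A\approx\Rad_{y,z}B$ for some $z\succeq x,y$. As Radon transforms are equivalences, this then holds for all such $z$. So $\sim$ is an equivalence relation. It is preserved by right translation by $\varpi^\nu$.

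If $\nu$ is dominant for $\Phi_H^+$, then $x-\nu\preceq x$, so $A\ast\Delta_{t_{-\nu}}=\Rad_{x-\nu,x}(A\varpi^{-\nu})\sim A\varpi^{-\nu}$. It follows that
\begin{equation}\label{eq:wak}
A\ast\scrJ_\nu\sim A\varpi^\nu\qquad\text{for all }A\in\scrD_\chi,\ \nu\in\bbX .
\end{equation}

\begin{definition}\label{def:vac}
Fix chambers $x_0\subset\bba$ and $z_0\in C_1$ with $x_0\preceq z_0$. The \emph{vacuum object} is $\Xi=\Rad_{x_0,z_0}^{-1}\delta(1,z_0)\in\scrD_\chi$. The \emph{Wakimoto objects} are the $\Xi\ast\scrJ_\nu$.
\end{definition}

\begin{proposition}\label{prop:vacuum}
The vacuum object has the following properties.
\begin{enumerate}
\item For every positive system $\Psi\supset\Phi_H^+$, there is $n$ with $\Psi_n=\Psi$ and $o_n=o+\sigma_\Psi$, such that $\Xi\sim\delta(n,z)$ for all $z\in C_n$.
\item $\Xi\ast\Delta_w\simeq\Xi\simeq\Xi\ast\nabla_w$ for $w\in W_\fin$.
\item $\End^\bullet(\Xi)=\La$, and $\Hom^\bullet(\Xi\ast\Delta_w,\Xi)=0$ for $w\notin W_\fin$.
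\end{enumerate}
\end{proposition}

\begin{proof}
(1) If $\Psi_n\supset\Phi_H^+$, then Lemma~\ref{lem:sky}(3) shows that all $\delta(n,z)$ with $z\in C_n$ are equivalent under $\sim$. For $\Psi=\Phi^+$ we take $n=1$. Any other $\Psi$ is reached by a gallery of Weyl chambers inside the $\Phi_H^+$-dominant cone, which crosses only hyperplanes of roots outside $\Phi_H$. We apply Lemma~\ref{lem:gauss} at each step, noting that $\sigma_{s_\al\Psi}=\sigma_\Psi-d_\al\al^\vee$ for $\al$ simple in $\Psi$.

(2) By \eqref{eq:braid} and Lemma~\ref{lem:rankone}(1), it suffices to show that $\Xi\ast\IC_s=0$ for the simple reflections $s\in W_\fin$. The wall of $s$ is $\gamma=\gamma(o)$ for a simple root $\gamma$ of $\Phi_H^+$. Let $x\subset\bba$ be a chamber with a face in this wall. Choose $\Psi\supset\Phi_H^+$ in which $\gamma$ is simple, and take $n$ as in (1). By \eqref{eq:sigma}, the inequality defining $C_n$ for the root $\gamma$ is $\gamma(z)>\gamma(o)$. Take $\nu\in\bbX$ with $\gamma(\nu)=0$, on which the other simple roots of $\Psi$ are large, and put $z=x+\nu$. Then $z\in C_n$, $z\succeq x$, and $z$ has a face in the same wall. In particular $\Rad_{x,z}\Xi\approx\delta(n,z)$.

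The groups $P_x$ and $P_z$ of Lemma~\ref{lem:P} are built from the same $\calM$. So $P_x\cap P_z=(J_x\cap J_z)\calM$, and the two extensions of $\chi$ agree on this group. The $\mathbb{P}^1$-bundle $LG/(J_x\cap J_z)\to LG/(P_x\cap P_z)$ is therefore a base change of both $\pr_x$ and $\pr_z$. We obtain
\[
\Rad_{x,z}\,\pr_x^*\pr_{x!}\,\Xi\simeq\pr_z^*\pr_{z!}\,\Rad_{x,z}\Xi\approx\pr_z^*\pr_{z!}\,\delta(n,z).
\]
Now $\pr_{z!}\delta(n,z)$ is the skyscraper at $n\in LG/P_z$. The stabilizer of this point in $N_0$ contains $nu_{-\gamma}(\frakp^{\gamma(o_n)})n^{-1}$, on which $\psi$ is non-trivial, while $\chi$ is trivial on $u_{-\gamma}(\frakp^{\gamma(o_n)})$. So the skyscraper is killed by $\av_0$. As $\Rad_{x,z}$ is an equivalence, $\Xi\ast\IC_s=0$.

(3) The first claim is Lemma~\ref{lem:sky}(1). By (2) and \eqref{eq:braid}, the space $\Hom^\bullet(\Xi\ast\Delta_w,\Xi)$ depends only on the double coset $W_\fin wW_\fin$. So we may assume that $w=t_{-\nu}$, with $\nu\ne0$ dominant for $\Phi_H^+$. Choose $\Psi\supset\Phi_H^+$ for which $\nu$ is dominant, and take $n$ as in (1). Let $z\succeq x_0$ lie in $C_n\cap C_{n\varpi^{-\nu}}$. By \eqref{eq:wak}, the equivalence $\Rad_{x_0,z}$ takes $\Xi\ast\Delta_w$ and $\Xi$ to shifts of $\delta(n\varpi^{-\nu},z)$ and $\delta(n,z)$. We conclude by Lemma~\ref{lem:sky}(2).
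\end{proof}

\subsection{Generation}

\begin{proposition}\label{prop:gen}
We have $\scrD_\chi=\langle\,\Xi\ast\scrJ_\nu:\nu\in\bbX\,\rangle$.
\end{proposition}

\begin{proof}
Let $A\in\scrC_{x_0}$. Put $x_i=x_0+2i\rho^\vee$, $U_i=U_{\Phi^+,x_i}$ and $A_i=\av_i\Rad_{x_0,x_i}A$. By \eqref{eq:wak}, each $\delta(\varpi^\nu,x_i)$ is either zero or a shift of $\Rad_{x_0,x_i}(\Xi\ast\scrJ_\nu)$. So it suffices to find $i$ with $A_i\in\langle\delta(\varpi^\nu,x_i):\nu\in\bbX\rangle$ in $\scrD_{x_i}$.

Let $\supp A_i\subset|LG|$ be the set of points with non-zero stalk. It is a constructible subset of a bounded closed subscheme, and hence quasi-compact. A point of $LG$ with values in an algebraically closed field is a point of $G$ with values in a discretely valued extension of $F$. For $f\in F[G]$, the function $v(f)$ is bounded below on $\supp A_i$, and the sets $\{v(f)\le c\}$ are open. Since $A_j\simeq\av_j\Rad_{x_i,x_j}A_i$ for $j\ge i$, formula \eqref{eq:stalk} gives, on geometric points,
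\begin{equation}\label{eq:supp}
\supp A_j\subset N_j\cdot\supp A_i\cdot U_j .
\end{equation}

Choose closed subsets $\emptyset=Y_0\subset Y_1\subset\dots\subset Y_m=G$ whose successive differences are the Bruhat cells $U^-\dot wB$. The last difference is the open cell $U^-B$. Suppose that $\supp A_i$ does not meet $LY_{r-1}$. Write $Y_r\setminus Y_{r-1}=U^-\dot wB$, and let $Z=\supp A_i\cap|LY_r|$, which is quasi-compact. Let $h_1,\dots,h_e\in F[G]$ generate the ideal of $Y_{r-1}$. The open sets $\{\min_av(h_a)\le c\}$ cover $Z$, so one of them contains $Z$. On the locus $h_a\ne0$, a regular function on the cell is the quotient of an element of $F[G]$ by a power of $h_a$. Hence every regular function on the cell has valuation bounded below on $Z$. Apply this to the coordinates on $(U^-\cap\dot wU^-\dot w^{-1})\times T\times U\simeq U^-\dot wB$. Together with \eqref{eq:supp}, we get a finite set $\Sigma\subset\bbX$ such that
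\begin{equation}\label{eq:cell}
\supp A_j\cap|LY_r|\subset\bigcup_{\nu\in\Sigma}N_j\,\dot w\varpi^\nu\,L^+T\,U_j\qquad\text{for all }j\gg0 .
\end{equation}

If $w\ne1$, some simple root of $\Psi_{\dot w}$ lies in $-\Phi^+$. So $x_j\notin C_{\dot w\varpi^\nu}$ for all $\nu\in\Sigma$ once $j$ is large. Then $A_j$ has zero stalk at these points $\dot w\varpi^\nu$. By equivariance and \eqref{eq:cell}, $\supp A_j$ does not meet $LY_r$.

By induction we reach $r=m$ and $w=1$. Now \eqref{eq:cell} says that $A_j$ has non-zero stalks only on finitely many $N_j$-orbits of points $\varpi^\nu\in\Fl_{x_j}$. Thus $A_j$ is a successive extension of extensions by zero of $(N_j,\psi)$-equivariant complexes on these orbits. The stabilizers are connected and pro-unipotent, so each of these pieces is a sum of shifts of $\av_j\delta(\varpi^\nu,x_j)$.
\end{proof}

\subsection{(Co)standard objects}
We identify $\bbX$ with $W_\fin\backslash W$ by $\la\mapsto W_\fin t_\la$, and write $\la\cdot w$ for the resulting right action of $W$. Let $w_\la$ be the shortest element of $W_\fin t_\la$, and put
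\[
\ell(\la)=\ell(w_\la),\qquad\Delta^\chi_\la=\Xi\ast\Delta_{w_\la},\qquad\nabla^\chi_\la=\Xi\ast\nabla_{w_\la}.
\]
By Proposition~\ref{prop:vacuum}(2), we may replace $w_\la$ by any element of its coset. So \eqref{eq:braid} gives, for a simple reflection $s$,
\begin{equation}\label{eq:step}
\Delta^\chi_{\la\cdot s}\simeq
\begin{cases}\Delta^\chi_\la\ast\Delta_s&\text{if }w_\la s>w_\la,\\ \Delta^\chi_\la\ast\nabla_s&\text{if }w_\la s<w_\la,\end{cases}
\end{equation}
and the same holds with $\Delta$ and $\nabla$ exchanged. If $\ell(\la)>0$, we can write $w_\la=w_{\la'}s$ with $\ell(\la')=\ell(\la)-1$.

\begin{theorem}\label{thm:exc}
The standard objects $\Delta^\chi_\la$ and the costandard objects $\nabla^\chi_\la$ satisfy:
\begin{enumerate}
\item $\Hom^\bullet(\Delta^\chi_\la,\nabla^\chi_\mu)$ is $\La$ in degree $0$ if $\la=\mu$, and vanishes otherwise.
\item There is a map $\Delta^\chi_\la\to\nabla^\chi_\la$ whose cone lies in $\langle\Delta^\chi_\mu:\ell(\mu)<\ell(\la)\rangle$.
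\item Each of the two families generates $\scrD_\chi$ under cones and shifts.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We use induction on $\ell(\mu)$. For $\ell(\mu)=0$, apply $\ast\Delta_{w_\mu^{-1}}$ and Proposition~\ref{prop:vacuum}(3). Otherwise write $w_\mu=w_{\mu'}s$ as above. Then
\[
\Hom^\bullet(\Delta^\chi_\la,\nabla^\chi_\mu)\simeq\Hom^\bullet(\Delta^\chi_\la\ast\Delta_s,\nabla^\chi_{\mu'})\simeq\Hom^\bullet(\Delta^\chi_{\la\cdot s},\nabla^\chi_{\mu'}).
\]
The second isomorphism is \eqref{eq:step} if $w_\la s>w_\la$. If $w_\la s<w_\la$, then $\la\ne\mu'$. The cone of $\Delta^\chi_\la\ast\Delta_s\to\Delta^\chi_\la\ast\nabla_s\simeq\Delta^\chi_{\la\cdot s}$ lies in $\langle\Delta^\chi_\la\rangle$, so by induction it has no maps to shifts of $\nabla^\chi_{\mu'}$. Finally, $\la\cdot s=\mu'$ if and only if $\la=\mu$.

(2) By \eqref{eq:step} and Lemma~\ref{lem:rankone}(1), both $\Delta^\chi_\mu\ast\Delta_s$ and $\Delta^\chi_\mu\ast\nabla_s$ lie in $\langle\Delta^\chi_\mu,\Delta^\chi_{\mu\cdot s}\rangle$. The claim follows by induction on $\ell(\la)$, using the composite $\Delta^\chi_{\la'}\ast\Delta_s\to\Delta^\chi_{\la'}\ast\nabla_s\to\nabla^\chi_{\la'}\ast\nabla_s$.

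(3) We just saw that $\langle\Delta^\chi_\la:\la\in\bbX\rangle$ is stable under all $\ast\Delta_w$ and $\ast\nabla_w$. It contains $\Xi$, so it equals $\scrD_\chi$ by Proposition~\ref{prop:gen}. By (2), the $\nabla^\chi_\la$ generate the same category.
\end{proof}

The proof of (2) only involves those $\mu$ for which $w_\mu$ and $w_\la$ have the same component in $\Omega$. So $\scrD_\chi$ is a direct sum of blocks indexed by $\Omega$. In each block, our two families form dual exceptional collections when ordered by length, with finitely many objects of each length. By \cite[Proposition 4]{Bez06}, there is a bounded t-structure on $\scrD_\chi$ whose halves $\scrD_\chi^{\le0}$ and $\scrD_\chi^{\ge0}$ are generated under extensions by the $\Delta^\chi_\la[m]$ and by the $\nabla^\chi_\la[-m]$ respectively, for $m\ge0$. Its heart $\scrP_\chi$ has finite length, with simple objects $L_\la$ indexed by $\bbX$ and $\End(L_\la)=\La$. If $\ell(\la)=0$, then $L_\la=\Delta^\chi_\la=\nabla^\chi_\la$.

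\section{Tilting modules}

In this section, we construct tilting objects in $\scrD_\chi$ together with deformations of them over $R$.

By \eqref{eq:counit}, the functor $\pi^*$ is bijective on $\Hom^i(L_\la,L_\mu)$ for $i\le0$. The objects $\pi^*L_\la$ generate $\scrM_\chi$. By \cite[1.3.13, 1.3.14]{BBDG18}, their closure under extensions $\scrP^\mon$ is the heart of a bounded t-structure on $\scrM_\chi$, and they are its simple objects. The functor $\pi^*$ is t-exact and conservative.

\begin{lemma}\label{lem:exact}
For every simple reflection $s$, the functor $\Theta_s$ is t-exact on $\scrM_\chi$. The objects $\Delta^\chi_\la$ and $\nabla^\chi_\la$ lie in $\scrP_\chi$.
\end{lemma}

\begin{proof}
By \eqref{eq:step}, one of the two triangles \eqref{eq:theta} exhibits $\Theta_s\pi^*\Delta^\chi_\la$ as an extension of $\pi^*\Delta^\chi_\la$ and $\pi^*\Delta^\chi_{\la\cdot s}$, in some order. So $\Theta_s$ is right t-exact. The same argument with $\nabla$ shows that it is left t-exact. Now \eqref{eq:theta} shows that $\ast\Delta_s$ is left t-exact and $\ast\nabla_s$ is right t-exact. The second claim follows by induction on $\ell(\la)$.
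\end{proof}

We call an object of $\scrP_\chi$ \emph{tilting} if it has both a standard and a costandard filtration. To deform such objects we pass to the stable category $\Pro(\scrM_\chi)$, to which all our functors extend. It has a t-structure with heart $\Pro(\scrP^\mon)$, whose cohomology functors $H^i$ commute with cofiltered limits. This is \cite[Proposition 2.13]{AGH19} for the opposite category.

For a finite length $R$-module $E$, place the corresponding local system on the fiber of $\pi$ over $1\in\Fl_{z_0}$, and apply $\Rad_{x_0,z_0}^{-1}$. This gives an exact $R$-linear functor $E\mapsto\Xi(E)\in\scrP^\mon$ with $\Xi(\La)=\pi^*\Xi$. Let $\hat\Xi$ be the pro-object $(\Xi(R/\frakm^n))_n$. The pro-system $\mathrm{Tor}^R_\bullet(\La,R/\frakm^n)$ is isomorphic to $\La$, so $\pi_\sharp\hat\Xi\simeq\Xi$. Put
\[
\hat\Delta_\la=\hat\Xi\ast\Delta_{w_\la},\qquad\hat\nabla_\la=\hat\Xi\ast\nabla_{w_\la}.
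\]
These are towers of successive extensions of $\pi^*\Delta^\chi_\la$, respectively of $\pi^*\nabla^\chi_\la$. So they lie in $\Pro(\scrP^\mon)$. Their images under $\pi_\sharp$ are $\Delta^\chi_\la$ and $\nabla^\chi_\la$.

\begin{lemma}\label{lem:free}
We have $\hat\Xi\ast\Delta_w\simeq\hat\Xi\simeq\hat\Xi\ast\nabla_w$ for $w\in W_\fin$. Moreover, $\Hom^\bullet(\hat\Delta_\la,\hat\nabla_\mu)$ vanishes for $\la\ne\mu$. For $\la=\mu$ it is a free $R$-module of rank one in degree $0$, and $\pi_\sharp$ identifies its reduction modulo $\frakm$ with $\Hom(\Delta^\chi_\la,\nabla^\chi_\la)$.
\end{lemma}

\begin{proof}
Let $w\in W_\fin$. By adjunction $\Hom^\bullet(\hat\Xi\ast\Delta_w,\pi^*\Xi)=\La$. So a non-zero map lifts through the tower to a map $\hat\Xi\ast\Delta_w\to\hat\Xi$, which becomes invertible under $\pi_\sharp$. Its cone has no maps to $\pi^*\scrD_\chi$, hence none to $\scrM_\chi$, and is therefore the zero pro-object. The claim for $\nabla_w$ follows by inversion.

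Consider the functor $\mathsf{h}(E)=\Hom^\bullet(\hat\Delta_\la,\Xi(E)\ast\nabla_{w_\mu})$. By adjunction $\mathsf{h}(\La)=\Hom^\bullet(\Delta^\chi_\la,\nabla^\chi_\mu)$. So $\mathsf{h}$ vanishes if $\la\ne\mu$. If $\la=\mu$, it is concentrated in degree $0$, exact, semilinear over $R$, and preserves lengths. Exactness gives $\mathsf{h}(R/\frakm^n)\otimes_R\La=\mathsf{h}(\La)$. Thus $\mathsf{h}(R/\frakm^n)$ is cyclic, and by length it is free of rank one over $R/\frakm^n$. The transition maps are surjective, and we pass to the limit.
\end{proof}

In particular, \eqref{eq:step} also holds for the $\hat\Delta_\la$ and the $\hat\nabla_\la$. Let $\hat\scrM=\langle\hat\Delta_\la:\la\in\bbX\rangle\subset\Pro(\scrM_\chi)$. By Lemma~\ref{lem:rankone}(2), it is stable under the functors $\ast\Delta_w$, $\ast\nabla_w$ and $\Theta_s$.

\begin{definition}
Let $\hat\scrT\subset\hat\scrM$ be the smallest full subcategory which contains $\hat\Xi$ and is stable under finite direct sums, under $\Theta_s$ for all simple reflections $s$, and under $\ast\Delta_\omega$ for all $\omega\in\Omega$.
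\end{definition}

For an additive category $\scrS$, let $K^b(\scrS)$ be its stable $\infty$-category of bounded complexes. Exact functors from $K^b(\scrS)$ to a stable category are the same as additive functors from $\scrS$. If $\scrS$ is $R$-linear, then $\scrS\otimes_R\La$ has the same objects, and its Hom spaces are reduced modulo $\frakm$.

\begin{proposition}\label{prop:tilt}
Every $X\in\hat\scrT$ is a successive extension of objects $\hat\Delta_\la$, and also of objects $\hat\nabla_\la$. In particular, $\pi_\sharp X$ is tilting. The inclusion and the functor $\pi_\sharp$ induce equivalences
\[
K^b(\hat\scrT)\simeq\hat\scrM,\qquad K^b(\hat\scrT\otimes_R\La)\simeq\scrD_\chi .
\]
\end{proposition}

\begin{proof}
As in Lemma~\ref{lem:exact}, $\Theta_s\hat\Delta_\la$ is an extension of $\hat\Delta_\la$ and $\hat\Delta_{\la\cdot s}$, and likewise for $\hat\nabla$. This gives the first claim. Let $X,X'\in\hat\scrT$. By Lemma~\ref{lem:free} and d\'evissage, $\Hom^\bullet(X,X')$ is a finite free $R$-module in degree $0$. Since $\frakm$ acts by zero on $\pi^*\pi_\sharp X'$, the functor $\pi_\sharp$ induces a map
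\[
\Hom(X,X')\otimes_R\La\to\Hom^\bullet(\pi_\sharp X,\pi_\sharp X'),
\]
which is bijective by the same d\'evissage. Thus both functors exist and are fully faithful.

Let $w_\la=\omega s_1\cdots s_m$ be a reduced expression. The standard filtration of $\Theta_{s_m}\cdots\Theta_{s_1}(\hat\Xi\ast\Delta_\omega)$ contains $\hat\Delta_\la$ once, and otherwise only objects $\hat\Delta_\mu$ with $\ell(\mu)<\ell(\la)$. Essential surjectivity follows by induction on the length and Theorem~\ref{thm:exc}(3).
\end{proof}

\section{Regular quotient}

In this section, we describe $\hat\scrT$ in terms of the root datum of $H$. We do so through a fiber functor on the quotient of $\scrP^\mon$ by the simple objects $\pi^*L_\la$ with $\ell(\la)>0$.

\subsection{The fiber functor}
Since $\scrP^\mon$ has finite length, its simple objects have projective covers in $\Pro(\scrP^\mon)$, and products of projectives are projective \cite{Gab62}. Let $\calP$ be the product of the projective covers of the $\pi^*L_\la$ with $\ell(\la)=0$. Put
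\[
\bbV=\Hom(\calP,-),\qquad\bbV^i=\bbV\circ H^i .
\]
The functor $\bbV$ is exact on $\Pro(\scrP^\mon)$, commutes with limits, and takes values in $R$-modules. The space $\bbV(\pi^*L_\la)$ is a line if $\ell(\la)=0$, and is zero otherwise.

\begin{lemma}\label{lem:V}
Let $s$ be a simple reflection.
\begin{enumerate}
\item If $X\in\scrP^\mon$ and $\Theta_sX=0$, then $\bbV(X)=0$.
\item For $X\in\Pro(\scrP^\mon)$, we have $\bbV^i(X\ast\Delta_s)=\bbV^i(X\ast\nabla_s)=0$ for $i\ne0$. For $X\in\scrP^\mon$, the spaces $\bbV^0(X\ast\Delta_s)$, $\bbV^0(X\ast\nabla_s)$ and $\bbV(X)$ have the same dimension.
\item There is a natural isomorphism $c_s\colon\bbV(X)\to\bbV^0(X\ast\nabla_s)$ on $\Pro(\scrP^\mon)$, whose composite with the map to $\bbV^0(X/a_s)=\bbV(X)/a_s\bbV(X)$ is the projection.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\ell(\la)=0$, then $\Theta_s\pi^*L_\la$ is an extension of two non-zero objects of the heart. Since $\Theta_s$ is exact, $\pi^*L_\la$ is not a composition factor of $X$.

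(2) Let $A\in\scrD_\chi$. By Lemmas~\ref{lem:rankone}(3) and~\ref{lem:exact}, $\Theta_s$ kills all cohomology objects of $\pi^*(A\ast\IC_s)$. By (1), so does $\bbV$. Lemma~\ref{lem:rankone}(1) now gives $\bbV^i(\pi^*A\ast\Delta_s)\simeq\bbV^i(\pi^*A)\simeq\bbV^i(\pi^*A\ast\nabla_s)$. This proves the claim for simple $X$. The rest follows by extensions and limits.

(3) By (2) and Lemma~\ref{lem:rankone}(2), the functor $\bbV'(X)=\bbV^0(X\ast\nabla_s)$ is exact, and the natural map $\bbV'(X)\to\bbV(X)/a_s\bbV(X)$ is surjective. Take $X=\calP$ and lift the class of $\mathrm{id}_\calP$ to $\bbV'(\calP)$. By Yoneda, we get a natural map $c_s\colon\bbV\to\bbV'$ with the stated composite. On a simple object $a_s$ acts by zero, so $c_s$ is injective there, and hence bijective by (2). Both functors are exact and commute with cofiltered limits, so $c_s$ is an isomorphism.
\end{proof}

By (2), the space $\bbV(\pi^*\Delta^\chi_\la)$ is a line for every $\la$. The argument of Lemma~\ref{lem:free}, applied to $E\mapsto\bbV(\Xi(E)\ast\Delta_{w_\la})$, then gives $\bbV(\hat\Delta_\la)\simeq R$. So $\bbV(X)$ is finite free over $R$ for $X\in\hat\scrT$. The next lemma adapts \cite[\S2.1]{BBM04}.

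\begin{lemma}\label{lem:socle}
An object of $\hat\scrT$ has no non-zero subobject and no non-zero quotient in $\Pro(\scrP^\mon)$ which is killed by $\bbV$.
\end{lemma}

\begin{proof}
We first show by induction on $\ell(\la)$ that $\bbV(L)\ne0$ for every simple subobject $L$ of $\pi^*\Delta^\chi_\la$. This is clear in length zero. Otherwise write $w_\la=w_{\la'}s$. Consider the map $\pi^*\Delta^\chi_{\la'}\to\pi^*\Delta^\chi_\la$ of Lemma~\ref{lem:rankone}(1). Its kernel and cokernel are killed by $\Theta_s$. So its kernel vanishes, by Lemma~\ref{lem:V}(1) and induction. If we had $\Theta_sL=0$, then \eqref{eq:theta} would give $L\ast\nabla_s\simeq L[1]$, and
\[
\Hom(L,\pi^*\Delta^\chi_{\la'}\ast\Delta_s)\simeq\Hom(L[1],\pi^*\Delta^\chi_{\la'})=0,
\]
which is absurd. So $L$ maps to zero in the cokernel. Hence it lies in $\pi^*\Delta^\chi_{\la'}$, and we are done by induction. Dually, $\bbV(L)\ne0$ for every simple quotient $L$ of $\pi^*\nabla^\chi_\la$. Here one uses the map $\pi^*\nabla^\chi_\la\to\pi^*\nabla^\chi_{\la'}$, and the fact that $\Theta_sL=0$ implies $L\ast\Delta_s\simeq L[-1]$.

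A subobject of $\hat\Delta_\la$ killed by $\bbV$ therefore maps to zero in every term of the tower, so it vanishes. A non-zero quotient of $\hat\nabla_\la$ has a simple quotient. This is a quotient of some term of the tower, so it is not killed by $\bbV$. Both properties are stable under extensions, and we conclude by Proposition~\ref{prop:tilt}.
\end{proof}

\subsection{The combinatorial category}
Let $\scrK$ be the category of finite free $R$-modules $M$ with a decomposition $M\otimes_RQ=\bigoplus_{\la\in\bbX}M^\la$ into $Q$-subspaces. Morphisms are the $R$-linear maps which respect the decompositions. For $w\in W$, let $M_w$ be $M$ with $r\in R$ acting as $w(r)$, and with $(M_w)^{\la\cdot w}=M^\la$. A simple reflection $s$ acts trivially on $R/a_s$, so
\[
\theta_sM=\{(m,m')\in M\oplus M_s: m-m'\in a_sM\}
\]
is an $R$-submodule of $M\oplus M_s$. It is an extension of $M$ by $a_sM_s$, hence free, and it inherits the decomposition of $(M\oplus M_s)\otimes_RQ$.

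\begin{definition}
Let $\scrS_H\subset\scrK$ be the smallest full subcategory which contains $R$, placed in degree $0\in\bbX$, and is stable under isomorphisms, finite direct sums, the functors $\theta_s$, and $M\mapsto M_\omega$ for $\omega\in\Omega$.
\end{definition}

This category depends only on $\La$ and on the based root datum of $H$.

To lift $\bbV$ to $\scrK$, let $\hat\scrM_Q$ be the homotopy category of $\hat\scrM$ with Hom spaces tensored with $Q$. It is triangulated, and the objects $X/a_s$ vanish in it. By Lemma~\ref{lem:rankone}(2), the functors $\ast\Delta_s$ and $\ast\nabla_s$ become isomorphic, so $\hat\Delta_\la\simeq\hat\nabla_\la$ in $\hat\scrM_Q$. By Lemma~\ref{lem:free}, $\hat\scrM_Q$ is then the direct sum, over $\la\in\bbX$, of copies of the bounded derived category of finite-dimensional $Q$-vector spaces. Thus every $X\in\hat\scrM$ has isotypic projectors $e_\la(X)\in\End(X)\otimes_RQ$, which commute with all morphisms. They satisfy
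\begin{equation}\label{eq:proj}
e_\la(X)\ast\nabla_w=e_{\la\cdot w}(X\ast\nabla_w).
\end{equation}
These projectors decompose $\bbV^0(X)\otimes_RQ$ functorially. In particular, we obtain $\bbV\colon\hat\scrT\to\scrK$.

\begin{theorem}\label{thm:soergel}
The functor $\bbV$ is an $R$-linear equivalence $\hat\scrT\simeq\scrS_H$. It intertwines $\ast\Delta_\omega$ with $M\mapsto M_\omega$, and $\Theta_s$ with $\theta_s$. It takes the map $\Theta_s\to\mathrm{id}$ to the first projection.
\end{theorem}

\begin{proof}
Let $X\in\hat\scrT$ and $M=\bbV(X)$. By naturality and \eqref{eq:proj}, the map $c_s$ is an $R$-linear isomorphism $M_s\simeq\bbV^0(X\ast\nabla_s)$ which respects the decompositions. As $M$ is free, $\bbV^{-1}(X/a_s)=0$. The definition of $\Theta_s$ as a fiber product therefore gives an exact sequence
\[
0\to\bbV(\Theta_sX)\to M\oplus\bbV^0(X\ast\nabla_s)\to M/a_sM .
\]
By Lemma~\ref{lem:V}(3), it identifies $\bbV(\Theta_sX)$ with $\theta_sM$ in $\scrK$, naturally in $X$ and compatibly with the maps to $M$. The functor $\ast\Delta_\omega$ is a t-exact autoequivalence which permutes the $\pi^*L_\la$ with $\ell(\la)=0$. So it fixes $\calP$ up to isomorphism, and we get a natural isomorphism $\bbV(X\ast\Delta_\omega)\simeq M_\omega$. Since $\bbV(\hat\Xi)\simeq R$, the essential image of $\bbV$ is $\scrS_H$.

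Let $X,X'\in\hat\scrT$. If a map $X\to X'$ is killed by $\bbV$, then so is its image, which vanishes by Lemma~\ref{lem:socle}. So $\bbV$ is faithful.

Now let $\varphi\colon\bbV(X)\to\bbV(X')$ be a morphism in $\scrK$. An element of $\End(\calP)$ defines an endomorphism of the functor $\bbV^0\otimes_RQ$ on $\hat\scrM_Q$. It acts on the line $\bbV(\hat\Delta_\la)\otimes_RQ$ by a scalar, and hence by that same scalar on $\bbV(X)^\la$ and on $\bbV(X')^\la$. So $\varphi$ commutes with $\End(\calP)$. Choose generators $m_1,\dots,m_n$ of $\bbV(X)$ over $R$. Let $Z$ be the image of the map $\calP^n\to X\oplus X'$ given by the pairs $(m_i,\varphi(m_i))$. Then $\bbV(Z)$ is the $\End(\calP)$-submodule generated by these pairs, which is the graph of $\varphi$. So $\bbV$ kills the kernel and the cokernel of $Z\to X$. The kernel is a subobject of $X'$ and the cokernel is a quotient of $X$, so both vanish by Lemma~\ref{lem:socle}. Thus $Z$ is the graph of a map $X\to X'$ which induces $\varphi$.
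\end{proof}

\section{Proof of the AB equivalence}

It remains to compare with Iwahori level. Let $\scrD_\IW(G,F)$ be the category of constructible Iwahori--Whittaker complexes on the affine flag variety of $G$ over $F$, as in \cite{AB09} and \cite[\S6]{ALWY}. It is a full subcategory of the category of all constructible complexes. Let $\Xi_\IW$ be the perverse extension by zero of the Artin--Schreier local system on the open cell $U^-_k\subset G_k/B_k$. By these references, the objects $\Xi_\IW\ast\Delta_{w_\la}$ and $\Xi_\IW\ast\nabla_{w_\la}$ are the standard and costandard perverse sheaves. Each family generates, and they satisfy the orthogonality of Theorem~\ref{thm:exc}(1). These facts come from the stratification by orbits and hold for either choice of $\La$.

\begin{lemma}\label{lem:baby}
If $\chi$ is trivial, the quotient functor restricts to an equivalence $\scrD_\IW(G,F)\simeq\scrD_\chi$. It commutes with $\ast\Delta_w$ and $\ast\nabla_w$, and takes $\Xi_\IW$ to a shift of $\Xi$.
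\end{lemma}

\begin{proof}
Here $o=0$, the alcove $\bba$ is a single chamber $x_0$, and $J_{x_0}$ is the standard Iwahori subgroup. Our (co)standard functors are the usual convolutions. We have $\Xi_\IW\approx\av_0\delta(1,x_0)$, which maps to a shift of $\Xi$. So the functor matches the two pairs of generating families, up to a common shift. It remains to see that it is non-zero on the line of maps from the $\la$-th standard object to the $\la$-th costandard object. The map of Theorem~\ref{thm:exc}(2) is in the image, since it is built from the maps $\Delta_s\to\nabla_s$. It is non-zero, because by (1) and (2) of that theorem its cone has no non-zero map to $\nabla^\chi_\la$.
\end{proof}

\begin{theorem}\label{thm:endo}
Let $\La$ be $\ql$ or $\fl$, and let $F'$ be $k(\!(t)\!)$ or a finite extension of $\breve{\mathbb{Q}}_p$. There are equivalences
\[
\scrD_\chi\simeq K^b(\scrS_H\otimes_R\La)\simeq\scrD_\IW(H,F').
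\]
Their composite takes $\Xi\ast\nabla_w\ast\Delta_{w'}$ to $\Xi_\IW\ast\nabla_w\ast\Delta_{w'}$ for all $w,w'\in W$. In particular, it matches standard, costandard and Wakimoto objects, and it identifies $\scrP_\chi$ with the category of Iwahori--Whittaker perverse sheaves.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:tilt} and Theorem~\ref{thm:soergel} give equivalences $\hat\scrM\simeq K^b(\scrS_H)$ and $\scrD_\chi\simeq K^b(\scrS_H\otimes_R\La)$, under which $\pi_\sharp$ is reduction modulo $\frakm$. The first takes $\hat\Xi$ to $R$, and $\ast\Delta_\omega$ to $M\mapsto M_\omega$. By \eqref{eq:theta}, it takes $\ast\Delta_s$ to the fiber of the first projection $\theta_s\to\mathrm{id}$. All the functors $\ast\Delta_w$ and $\ast\nabla_w$ are composites of these functors and their inverses. Hence the complex corresponding to
\[
\Xi\ast\nabla_w\ast\Delta_{w'}\simeq\pi_\sharp(\hat\Xi\ast\nabla_w\ast\Delta_{w'})
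\]
depends only on $w$, $w'$, $\La$ and the based root datum of $H$.

Now apply all of this to the group $H$ over $F'$ and the trivial character sheaf. We find the same category $\scrS_H$ and the same complexes. We conclude by Lemma~\ref{lem:baby}, after a shift.
\end{proof}

Finally, let $\La=\ql$. We use the theorem of Arkhipov--Bezrukavnikov \cite{AB09} in the form given in \cite[\S\S6.5--6.6, Propositions 7.1.5 and 7.2.8]{AR}. For every split $H$, there is an equivalence
\begin{equation}\label{eq:AB}
\Perf([\hat H\backslash\Spr])\simeq\scrD_\IW(H,k(\!(t)\!)).
\end{equation}
It takes the line bundle $\calO(\nu)$ to $\Xi_\IW\ast\scrJ_\nu$, and $V\otimes\calO$ to a tilting object for $V\in\Rep(\hat H)$. It takes the exotic objects $\Delta^{\mathrm{ex}}_\nu$ and $\nabla^{\mathrm{ex}}_\nu$ of \cite{Bez06} to the standard and costandard sheaves. Moreover, the quotient of the perverse heart by the simple objects with $\ell(\nu)>0$ is $\Rep(Z_{\hat H}(n_0))$, for $n_0$ a regular nilpotent element. The functor is built from an additive functor by passing to complexes and to a quotient, so it is defined on $\infty$-categories; compare \cite[\S5]{ALWY}.

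\begin{theorem}\label{thm:AB}
Let $\La=\ql$. For every split $G$, every $p$ and every character sheaf $\chi$ on $L^+T$, there is an equivalence
\[
\scrF_\chi\colon\Perf([\hat H\backslash\Spr])\xrightarrow{\ \sim\ }\scrD_\chi
\]
with the following properties.
\begin{enumerate}
\item $\scrF_\chi(\calO(\nu))\simeq\Xi\ast\scrJ_\nu$ for all $\nu\in\bbX$. The Radon transform of this object to a sufficiently dominant chamber $z$ is a shift of the skyscraper $\delta(\varpi^\nu,z)$.
\item $\scrF_\chi(\Delta^{\mathrm{ex}}_\nu)\simeq\Delta^\chi_\nu$ and $\scrF_\chi(\nabla^{\mathrm{ex}}_\nu)\simeq\nabla^\chi_\nu$. Thus $\scrF_\chi$ identifies the heart of the exotic t-structure with $\scrP_\chi$.
\item $\scrF_\chi(V\otimes\calO)$ is tilting for every $V\in\Rep(\hat H)$.
\item The quotient of $\scrP_\chi$ by the simple objects $L_\nu$ with $\ell(\nu)>0$ is equivalent to $\Rep(Z_{\hat H}(n_0))$ as an abelian category.
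\end{enumerate}
\end{theorem}

\begin{proof}
Compose \eqref{eq:AB} with the equivalence of Theorem~\ref{thm:endo} for $F'=k(\!(t)\!)$. The second sentence of (1) follows from \eqref{eq:wak}. The other assertions are the properties of \eqref{eq:AB} recalled above.
\end{proof}

\end{document}
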